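\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand\P{\mathbb{P}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}

\title[Demailly's approximation conjecture for curves]{Domination, extremal currents and Demailly's approximation conjecture for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

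\begin{document}

\begin{abstract}
We disprove Demailly's conjecture on the approximation of positive closed currents by effective cycles in bi-dimension $(1,1)$, the only bi-dimension not covered by the counterexamples of Babaee--Huh and Adiprasito--Babaee. The conjecture fails in every birational class of dimension at least three, on a Fano fourfold, and on smooth hypersurfaces of projective space. The proof combines two results. First, if a submanifold has negative normal bundle along one curve, then cycles which approximate an extremal current near this curve must lie in the submanifold, up to negligible mass. Second, in any K\"ahler class in dimension at least two, a generic current with continuous potentials is extremal.
\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 32U40, 32C30, 14C30, 32J25.

\section{Introduction} \label{s:intro}

Effective cycles are the basic examples of positive closed currents, and one would like to know which currents are their limits. The question goes back to Lelong \cite{Lelong}. In \cite{Demailly82}, Demailly proposed the following answer and showed that it implies the Hodge conjecture; see also \cite[Ch.~13]{DemaillyAM}. It is often called the Hodge conjecture for positive currents.

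\medskip\noindent
{\bf Demailly's conjecture.} {\it Let $X$ be a projective manifold of dimension $k$. Let $T$ be a strongly positive closed current of bi-dimension $(q,q)$ on $X$ whose class is a real combination of rational Hodge classes. Then $T$ is a weak limit of currents $\sum_j\lambda_j[Z_j]$, where the sums are finite, $\lambda_j\geq0$, and the $Z_j$ are subvarieties of dimension $q$.}

\medskip

Demailly proved the statement for $q=k-1$; refinements are due to Duval--Sibony \cite{DuvalSibony} and Guedj \cite{Guedj}. Babaee and Huh \cite{BH} found a counterexample for $k=4$ and $q=2$. Adiprasito and Babaee \cite{AB} then gave counterexamples for all $2\leq q\leq k-2$. These are extremal currents whose classes violate the Hodge index theorem. That obstruction needs $q\geq2$. To our knowledge, the case $q=1$, and with it the conjecture for threefolds, has remained open. Our aim is to settle this case.

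We first fix the setting. For a compact K\"ahler manifold $X$, let $\mC(X)$ be the cone of positive closed currents of bi-dimension $(1,1)$, with the weak topology. In this bi-dimension, positivity and strong positivity coincide. Each $T\in\mC(X)$ has a class $\{T\}$ in $H_2(X,\R)$. Let $N_1(X)$ be the real subspace spanned by the classes of curves. We call $T$ {\it approximable} if it is a limit of effective real $1$-cycles. When $X$ is projective, the Hodge conjecture holds for curve classes by the theorems of Lefschetz. So Demailly's conjecture for $q=1$ says that $T$ is approximable as soon as $\{T\}\in N_1(X)$. Its cohomological consequence is true: by Kleiman's criterion, $\{T\}$ is then a limit of effective classes.

Our approach has points in common with the work of Dinh, Nguy\^en and Vu on periodic points \cite{DNV}, which builds on the theory of densities of Dinh--Sibony \cite{DS}; see also \cite{DNT}. They control the position of a sequence of cycles relative to a submanifold by looking only at the limit current. They estimate masses on the blow-up of the submanifold, using a truncated potential of the exceptional divisor. They identify the limits of auxiliary sequences by observing that these are closed and dominated by the main limit. In their situation, the conclusion is that intersections of excess dimension are negligible. We use the same truncation and reach the opposite conclusion: for suitable limits, everything {\it except} the excess intersection is negligible.

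Recall that a non-zero positive closed current $T$ is {\it extremal} if every positive closed current $T'\leq T$ is a multiple of $T$. Here is our first result.

\begin{theorem}\label{t:main_1}
Let $V$ be a proper connected submanifold of a compact K\"ahler manifold $X$. Let $C\subset V$ be a smooth connected curve on which the conormal bundle $N_V^*$ is ample. Then $[C]$ has an open neighbourhood $\mU$ in $\mC(X)$ with the following property. If $T\in\mU$ is extremal and $T_n\to T$ in $\mC(X)$, then the mass of $T_n$ on $X\setminus V$ tends to $0$.
\end{theorem}

If such a current $T$ is approximable in $X$, it is therefore approximable in $V$. Its class in $H_2(V,\R)$ must then belong to $N_1(V)$. This condition can be strictly stronger than the one in the conjecture, because $H_2(V,\R)\to H_2(X,\R)$ may kill transcendental classes.

To exploit this, we need extremal currents close to $[C]$ with transcendental classes. Irreducible curves are extremal \cite{Lelong}, but they are of no use here. Our second result supplies the currents we need. For a K\"ahler form $\theta$, let $\mP(\theta)$ be the set of continuous real functions $v$ with $\theta+\ddc v\geq0$. It is a complete metric space for the uniform distance.

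\begin{theorem}\label{t:main_2}
Let $\theta$ be a K\"ahler form on a compact complex manifold of dimension at least $2$. Then $\theta+\ddc v$ is extremal for all $v$ in a dense $G_\delta$ subset of $\mP(\theta)$.
\end{theorem}

The local model in the proof is a tropical current. Its extremality rests on the mechanism of Demailly's example $\ddc\log\max(1,|z_1|,|z_2|)$ in \cite{Demailly82}, which was generalized by Babaee \cite{Babaee}. We insert this model in many small cubes and then apply Baire's theorem.

Our main result follows from these two theorems.

\begin{theorem}\label{t:main_3}
Demailly's conjecture is false for $q=1$ in every dimension $k\geq3$. More precisely, each of the following manifolds $X$ carries an extremal current $T\in\mC(X)$ which is homologous to a smooth curve and is not approximable.
\begin{enumerate}
\item[(1)] The blow-up of an arbitrary projective manifold of dimension at least $3$ along a suitable smooth curve. For instance, one can blow up $\P^3$ along a smooth curve cut out by a quintic on a smooth quartic surface of Picard number less than $20$.
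\item[(2)] A general hypersurface of degree $d\geq2k$ in $\P^{k+1}$ containing such a quartic surface, for $k\geq4$.
\item[(3)] The blow-up of $\P^4$ along a smooth intersection of a quadric and a cubic with Picard number less than $20$. This is a Fano fourfold.
\end{enumerate}
\end{theorem}

Together with \cite{Demailly82,BH,AB}, this shows that for $1\leq q\leq k-1$ the conjecture holds on all projective $k$-folds if and only if $q=k-1$. In case (2), the space $H_2(X,\R)$ is a line. So the conjecture cannot be repaired by asking that $\{T\}$ be movable, or a complete intersection class. All our currents have mass on a surface. We do not decide whether smooth positive closed forms with class in $N_1(X)$ are always approximable.

The paper is organized as follows. Section \ref{s:domination} contains the mass estimate on the blow-up and the proof of Theorem \ref{t:main_1}. In bi-dimension $(1,1)$ the estimate is elementary, so the general theory of densities is not needed. In Section \ref{s:extremal}, we study the currents dominated by the local model and prove Theorem \ref{t:main_2}. In Section \ref{s:curves}, we derive a criterion for the failure of the conjecture and check it on the three families of Theorem \ref{t:main_3}.

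\medskip\noindent
{\bf Main notation.} Manifolds are connected. Each compact K\"ahler manifold carries a fixed K\"ahler form, usually denoted by $\omega$. A positive current $T$ of bi-dimension $(q,q)$ has mass $\|T\|:=\langle T,\omega^q\rangle$. Its restriction to a Borel set $B$ is $\one_BT$. For a current $R$ of order $0$, we write $\|R\|_{-2}$ for the supremum of $|\langle R,\phi\rangle|$ over test forms with $\|\phi\|_{\Cc^2}\leq1$. On sets of bounded mass, this norm defines the weak topology. We use $\ddc={i\over\pi}\partial\overline\partial$. On a surface, we identify $H^2$ with $H_2$ by Poincar\'e duality.

\section{Domination and mass near a submanifold} \label{s:domination}

In this section, we prove Theorem \ref{t:main_1}. We use two classical facts about a positive closed current $R$ and a closed complex submanifold $W$; see \cite{Skoda} and \cite[Ch.~III, \S2]{DemaillyBook}.

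The first is Skoda's extension theorem. If $R$ is defined outside $W$ and has finite mass, its extension by $0$ is closed. In particular, when $R$ is defined everywhere, both $\one_WR$ and $R-\one_WR$ are closed. The second is the support theorem. If $R$ is supported by $W$, it is the direct image of a unique positive closed current on $W$.

Let $V$ be a proper submanifold of a compact K\"ahler manifold $(X,\omega)$. Define
$$\mK_V:=\text{the closure in $\mC(X)$ of }\ \{R\in\mC(X):\ \one_VR=0\}.$$
This is a closed convex cone.

Let $\Pi:\widehat X\to X$ be the blow-up along $V$ and put $\widehat V:=\Pi^{-1}(V)$. If $V$ is a hypersurface, $\Pi$ is the identity. The divisor $\widehat V$ is the bundle of lines in $N_V$, and the restriction of $\mO(\widehat V)$ to it is the tautological line bundle. Thus, for a submanifold $W\subset V$, the bundle $N_V^*$ is ample on $W$ exactly when $\mO(-\widehat V)$ is ample on $\Pi^{-1}(W)$.

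By the usual construction of K\"ahler forms on a blow-up, there are a smooth closed real $(1,1)$-form $\hat\beta$ cohomologous to $[\widehat V]$ and a constant $A>0$ such that
$$\hat\omega:=A\,\Pi^*\omega-\hat\beta$$
is K\"ahler. We measure masses on $\widehat X$ with $\hat\omega$. For $\widehat R\in\mC(\widehat X)$, write $\widehat R\cdot\widehat V:=\langle\widehat R,\hat\beta\rangle$. Then
\begin{equation}\label{e:mass}
\|\widehat R\|=A\,\|\Pi_*\widehat R\|-\widehat R\cdot\widehat V.
\end{equation}

The next lemma uses the same truncation as the proof of \cite[Prop.~2.5]{DNV}.

\begin{lemma}\label{l:lift}
For every $R\in\mK_V$, there is $\widehat R\in\mC(\widehat X)$ with $\Pi_*\widehat R=R$ and $\widehat R\cdot\widehat V\geq0$.
\end{lemma}
\proof
Suppose first that $\one_VR=0$. Write $[\widehat V]-\hat\beta=\ddc u$. We identify $\widehat X\setminus\widehat V$ with $X\setminus V$. On this set, $u$ is smooth and $A\omega+\ddc u=\hat\omega$. Moreover, $u$ tends to $-\infty$ along $V$.

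Let $\chi$ be a smooth convex function on $\R$ with $\chi(t)=\max(t,0)$ for $|t|\geq1$. Put $u_n:=\chi(u+n)-n$. This function is constant near $V$, so it is smooth on $X$. Since $0\leq\chi'\leq1$ and $\chi''\geq0$, the form $A\omega+\ddc u_n$ is semi-positive. It equals $\hat\omega$ on $\{u>1-n\}$. As $R$ is closed, we get
$$\int_{\{u>1-n\}}R\wedge\hat\omega\leq\langle R,A\omega+\ddc u_n\rangle=A\|R\|.$$
Hence $R$, viewed on $\widehat X\setminus\widehat V$, has mass at most $A\|R\|$. Its extension $\widehat R$ by $0$ is closed, and $\Pi_*\widehat R=R$ because $\one_VR=0$. By \eqref{e:mass}, we have $\widehat R\cdot\widehat V\geq0$.

In general, $R$ is a limit of currents $R_n$ with $\one_VR_n=0$. Their lifts satisfy $\|\widehat R_n\|\leq A\|R_n\|$, so they have bounded mass. Any limit value of $(\widehat R_n)$ has the required properties.
\endproof

\begin{proposition}\label{p:negative}
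Let $W\subset V$ be a submanifold on which $N_V^*$ is ample. Then no non-zero current in $\mK_V$ is supported by $W$.
\end{proposition}
\proof
Suppose that $R\in\mK_V$ is non-zero and supported by $W$. Take $\widehat R$ as in Lemma \ref{l:lift}. Write $\widehat R=\widehat R_1+\widehat R_2$ with $\widehat R_1:=\one_{\Pi^{-1}(W)}\widehat R$. Both terms are positive and closed.

We have $\Pi_*\widehat R_2=\one_{X\setminus W}R=0$. So \eqref{e:mass} gives $\widehat R_2\cdot\widehat V=-\|\widehat R_2\|\leq0$. Next, $\Pi_*\widehat R_1=R$, so $\widehat R_1$ is a non-zero positive closed current on the manifold $\Pi^{-1}(W)$. The restriction of $-\hat\beta$ to this manifold is cohomologous to a K\"ahler form. Therefore $\widehat R_1\cdot\widehat V<0$. Adding the two inequalities contradicts $\widehat R\cdot\widehat V\geq0$.
\endproof

We say that $T\in\mC(X)$ is {\it trapped by $V$} if $0$ is the only current $T'\in\mK_V$ such that $T'\leq T$.

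\begin{lemma}\label{l:trapped}
Assume that $T$ is trapped by $V$. If $T_n\to T$ in $\mC(X)$, then $\|\one_{X\setminus V}T_n\|\to0$. In particular, $T$ is a current on $V$. If $T$ is approximable in $X$, then it is approximable in $V$, and its class in $H_2(V,\R)$ belongs to $N_1(V)$.
\end{lemma}
\proof
The currents $\one_{X\setminus V}T_n$ belong to $\mK_V$ and are dominated by $T_n$. So they have bounded mass, and each of their limit values belongs to $\mK_V$ and is dominated by $T$. These limit values vanish, which proves the first assertion. Taking $T_n=T$ gives the second one.

Suppose now that the $T_n$ are effective real $1$-cycles. Then $\one_VT_n$ is the part of $T_n$ formed by the components contained in $V$, and it converges to $T$ in $X$. Smooth forms on $V$ extend to $X$, so the convergence also holds in $V$. The last assertion follows because $N_1(V)$ is closed in $H_2(V,\R)$.
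\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_1}.}
Put $\mU:=\mC(X)\setminus\mK_V$. This set is open, and it contains $[C]$ by Proposition \ref{p:negative}. Let $T\in\mU$ be extremal. If $T'\in\mK_V$ and $T'\leq T$, then $T'=cT$ with $c\geq0$. Since $\mK_V$ is a cone which does not contain $T$, we have $c=0$. So $T$ is trapped by $V$, and Lemma \ref{l:trapped} applies.
\hfill$\square$

\section{Extremal currents in K\"ahler classes} \label{s:extremal}

In this section, we prove Theorem \ref{t:main_2}. Throughout, $m\geq2$. We begin with the local model.

\begin{lemma}\label{l:model}
Let $\theta$ be a K\"ahler form with constant coefficients on a domain $U\subset\C^m$. Let $K\subset U$ be compact and connected, and let $\epsilon>0$. Then there is a continuous function $v$, with compact support in $U$ and $|v|\leq\epsilon$, such that
\begin{enumerate}
\item[(1)] the current $T:=\theta+\ddc v$ is positive;
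\item[(2)] every positive closed current $T'\leq T$ on $U$ is a constant multiple of $T$ near $K$.
\end{enumerate}
\end{lemma}
\proof
Write $z=x+iy$ with $x,y\in\R^m$. After a complex linear change of coordinates, we have $\theta=\ddc\psi$ with $\psi:=|x|^2/2$.

Fix a lattice $\Lambda\subset\R^m$ such that each face of codimension $2$ of its Voronoi tiling lies in exactly three cells. For $m=2$, the only case used in Section \ref{s:curves}, take the tiling by regular hexagons. In general, take the lattice $A_m^*$, whose cells are permutohedra \cite[Ch.~21]{CS}. For $\delta>0$ and $a\in\delta\Lambda$, put $\ell_a(x):=\langle a,x\rangle-|a|^2/2$. Define
$$\psi_\delta:=\max_{a\in\delta\Lambda}\ell_a=\psi-{1\over2}\dist(x,\delta\Lambda)^2.$$
This function is convex, hence plurisubharmonic (p.s.h.). It equals $\ell_a$ over the Voronoi cell $P_a$ of $a$.

Choose a smooth function $0\leq\chi\leq1$, with compact support in $U$, equal to $1$ on a neighbourhood $U'$ of $K$. Choose $0<\kappa\leq\epsilon$ so small that $\psi-\kappa\chi$ is p.s.h., and put
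$$v:=\max(\psi_\delta-\psi,-\kappa\chi).$$
Then $-\kappa\chi\leq v\leq0$, and $\psi+v$ is a maximum of two p.s.h. functions. This gives (1). For $\delta$ small, we have $T=\ddc\psi_\delta$ on $U'$. We now prove (2) for $\delta$ small enough.

Over the interior of $P_a$, we have $d^c\psi_\delta=d^c\ell_a$. Stokes' formula gives
$$\ddc\psi_\delta=\sum_F[F\times\R^m]\wedge\eta_F.$$
Here $F=P_a\cap P_b$ runs over the facets of the tiling, suitably oriented, and $\eta_F:=d^c(\ell_a-\ell_b)$. The form $\eta_F$ is a non-zero constant multiple of $\langle a-b,dy\rangle$. The term indexed by $F$ is a positive measure times the rank one form $d(\ell_a-\ell_b)\wedge d^c(\ell_a-\ell_b)$. These measures are mutually singular.

A semi-positive Hermitian matrix dominated by one of rank one is proportional to it. By the Radon--Nikodym theorem, a positive closed current $T'\leq T$ can therefore be written on $U'$ as
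$$T'=\sum_Fh_F\,[F\times\R^m]\wedge\eta_F,$$
with measurable functions $0\leq h_F\leq1$.

Consider a product of two balls $G\times G'\subset U'$, and a facet $F\subset G$. Over the relative interior of $F$, the equation $dT'=0$ reads $dh_F\wedge\eta_F=0$ in the sense of distributions. Since $F\times G'$ is convex, $h_F$ is there a function of $\langle a-b,y\rangle$ alone.

Now let $L$ be a face of codimension $2$ whose three facets $F_1,F_2,F_3$ lie in $G$. The forms $h_{F_i}\eta_{F_i}$ are closed and depend only on $y$. So, near the relative interior of $L\times G'$, we have
$$dT'=[L\times G']\wedge\sum_{i=1}^3\sigma_ih_{F_i}\eta_{F_i},$$
where the signs $\sigma_i$ depend only on the orientations. The case $T'=T$ shows that $\sum\sigma_i\eta_{F_i}=0$. The centres of the three cells around $L$ lie on a sphere, so they are not collinear. Hence any two of the $\eta_{F_i}$ are linearly independent. We deduce from $dT'=0$ that
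$$h_{F_1}=h_{F_2}=h_{F_3}\quad\text{almost everywhere on }G'.$$
The differential of this common function is proportional to both $\eta_{F_1}$ and $\eta_{F_2}$. So the function is constant.

Let $G_0$ be the ball concentric with $G$ of half the radius. For $\delta$ small, the cells meeting $G_0$ and all their neighbours lie in $G$. Any two facets of a cell are joined by a chain of facets meeting in codimension $2$. Any two cells meeting $G_0$ are joined by a chain of such cells sharing facets. Thus $T'$ is a constant multiple of $T$ on $G_0\times G'$.

Finally, cover $K$ by finitely many boxes $G_0\times G'$ of this type, each meeting $K$ and chosen independently of $\delta$. Their union is connected. For $\delta$ small, $T$ has positive mass on each non-empty intersection of two boxes. So all the constants agree.
\endproof

From now on, $(M,\omega)$ is a compact K\"ahler manifold of dimension $m$ and $\theta$ is a K\"ahler form on $M$.

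\begin{lemma}\label{l:flat}
For every $\epsilon>0$, there are finitely many disjoint open cubes $U_j$, in holomorphic charts of $M$, and a smooth real function $\varphi$ with the following properties. The complement of $\bigcup U_j$ has volume less than $\epsilon$, we have $\|\varphi\|_{\Cc^2}<\epsilon$, and $\theta+\ddc\varphi$ has constant coefficients on each $U_j$.
\end{lemma}
\proof
Choose finitely many disjoint closed coordinate cubes which cover $M$ up to a set of volume less than $\epsilon/2$. Near each of them, write $\theta=\ddc\psi$ with $\psi$ smooth. Fix a smooth function $\chi$, with compact support in the open unit cube centred at $0$, equal to $1$ on the concentric cube of side $1-\gamma$. Here $\gamma>0$ is small in terms of $\epsilon$ and the chosen charts.

Subdivide each of our cubes into small equal cubes. On a small cube of centre $a$ and side $r$, put
$$\varphi(z):=\chi\big((z-a)/r\big)\big(\psi_a(z)-\psi(z)\big),$$
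where $\psi_a$ is the Taylor polynomial of degree $2$ of $\psi$ at $a$. Put $\varphi:=0$ elsewhere. On that cube, $\|\varphi\|_{\Cc^2}=O(r)$. On the concentric cube of side $(1-\gamma)r$, the form $\theta+\ddc\varphi=\ddc\psi_a$ is constant. Take these concentric cubes as the $U_j$, with the subdivision fine enough.
\endproof

For a non-zero positive closed $(1,1)$-current $T$ on $M$, define
$$e(T):=\sup_{T'}\Big\|T'-{\|T'\|\over\|T\|}\,T\Big\|_{-2},$$
where $T'$ runs over the positive closed currents with $T'\leq T$. Then $T$ is extremal if and only if $e(T)=0$. The function $e$ is upper semi-continuous. Indeed, if $T_n\to T$ and $T_n'\leq T_n$ are positive and closed, then $(T'_n)$ is relatively compact and its limit values are dominated by $T$.

\begin{proposition}\label{p:almost}
There are functions $w_n\in\mP(\theta)$, converging uniformly to $0$, such that $e(\theta+\ddc w_n)\to0$.
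\end{proposition}
\proof
Fix $n$ large and apply Lemma \ref{l:flat} with $\epsilon=1/n$. We obtain cubes $U_j$ and a K\"ahler form $\theta_n:=\theta+\ddc\varphi_n$, with $\theta_n\to\theta$ uniformly. The objects indexed by $j$ also depend on $n$.

Choose smooth functions $0\leq\rho_j\leq1$, supported in closed cubes $K_j\subset U_j$, such that $\rho:=\sum\rho_j$ satisfies $\int(1-\rho)\omega^m=O(1/n)$. Apply Lemma \ref{l:model} to $\theta_n$, $U_j$ and $K_j$. We take the resulting functions $v_j$ so small that
\begin{equation}\label{e:small}
|v_j|\leq1/n\qquad\text{and}\qquad\sum_j\|\rho_j\ddc v_j\|_{-2}\leq1/n.
\end{equation}
This is possible because $\langle\rho_j\ddc v_j,\phi\rangle=\int v_j\,\ddc(\rho_j\phi)$ and the $\rho_j$ are already fixed. Put
$$w_n:=\varphi_n+\sum_jv_j\qquad\text{and}\qquad T_n:=\theta+\ddc w_n.$$
Then $w_n\in\mP(\theta)$, $w_n\to0$ uniformly, and $T_n\to\theta$.

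Consider any sequence of positive closed currents $T'_n\leq T_n$. By Lemma \ref{l:model}, there are constants $0\leq c_j\leq1$ with $\rho_jT'_n=c_j\rho_jT_n$. Setting $h_n:=\sum c_j\rho_j$, we get
\begin{equation}\label{e:split}
T'_n=h_n\theta_n+\sum_jc_j\rho_j\ddc v_j+(1-\rho)T'_n.
\end{equation}
The middle term tends to $0$ by \eqref{e:small}. Since $T_n$ and $\theta_n$ are cohomologous, the mass of the last term is at most
$$\big\langle(1-\rho)T_n,\omega^{m-1}\big\rangle=\int(1-\rho)\,\theta_n\wedge\omega^{m-1}-\sum_j\big\langle\rho_j\ddc v_j,\omega^{m-1}\big\rangle=O(1/n).$$

We have $0\leq h_n\leq1$. So \eqref{e:split} shows that each limit value of $(T'_n)$ has the form $h\theta$ with $h\in L^\infty(M)$. This current is closed, that is, $dh\wedge\theta=0$. As $m\geq2$, multiplication by $\theta$ is injective on $1$-forms. Hence $h$ is constant. Along the corresponding subsequence, $\|T_n'\|/\|T_n\|$ tends to $h$. We conclude that
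$$T'_n-{\|T'_n\|\over\|T_n\|}\,T_n\to0.$$
Since the sequence $(T'_n)$ was arbitrary, $e(T_n)\to0$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main_2}.}
For $l\geq1$, let $\mP_l$ be the set of $v\in\mP(\theta)$ with $e(\theta+\ddc v)<1/l$. It is open, by the semi-continuity of $e$.

If $v$ is smooth and $\theta+\ddc v$ is K\"ahler, then Proposition \ref{p:almost}, applied to this form, shows that $v$ lies in the closure of $\mP_l$. Such functions are dense in $\mP(\theta)$. To see this, multiply a given element of $\mP(\theta)$ by $1-\epsilon$ and apply Richberg's regularization theorem \cite{Richberg}. So each $\mP_l$ is dense. By Baire's theorem, $\bigcap_l\mP_l$ is a dense $G_\delta$ set. It consists of the functions $v$ for which $\theta+\ddc v$ is extremal.
\hfill$\square$

\section{Currents versus algebraic curves} \label{s:curves}

In this section, we prove Theorem \ref{t:main_3}. All three cases follow from one criterion.

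\begin{theorem}\label{t:main_4}
Let $C\subset S\subset V\subsetneq X$ be projective manifolds, where $S$ is a surface and $C$ is an ample curve on $S$. Assume that
\begin{enumerate}
\item[(i)] the conormal bundle of $V$ in $X$ is ample on $C$;
\item[(ii)] there is a class $\tau\in H^{1,1}(S,\R)$ whose image in $H_2(X,\R)$ is zero and whose image in $H_2(V,\R)$ is not in $N_1(V)$.
\end{enumerate}
Then every neighbourhood of $[C]$ in $\mC(X)$ contains an extremal current $T$ which is homologous to $C$ and is not approximable. One can take for $T$ a current on $S$ with continuous local potentials.
\end{theorem}
\proof
Let $\mU$ be as in Theorem \ref{t:main_1}; we may shrink it at will. We regard currents on $S$ as currents on $X$.

Choose a metric on $\mO_S(C)$ whose curvature $\theta_0$ is a K\"ahler form, and a section $s$ defining $C$. The forms $\theta_0+{1\over2}\ddc\log(|s|^2+\epsilon)$ are bounded below by $\epsilon(|s|^2+\epsilon)^{-1}\theta_0$, so they are K\"ahler. They converge to $[C]$ as $\epsilon\to0$. Fix one of them, say $\theta_1$, which belongs to $\mU$.

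Let $\alpha$ be a smooth closed real $(1,1)$-form in the class $\tau$. For $t>0$ small, $\theta:=\theta_1+t\alpha$ is a K\"ahler form on $S$ and belongs to $\mU$. By Theorem \ref{t:main_2}, there is $v\in\mP(\theta)$ such that $T:=\theta+\ddc v$ is extremal on $S$ and belongs to $\mU$. Any positive closed current on $X$ dominated by $T$ is a current on $S$, by the support theorem. So $T$ is also extremal on $X$.

The class of $T$ on $S$ is $\{C\}+t\tau$. By (ii), $T$ is homologous to $C$ in $X$, and its class in $V$ is not in $N_1(V)$. On the other hand, we saw in the proof of Theorem \ref{t:main_1} that $T$ is trapped by $V$. By Lemma \ref{l:trapped}, it is not approximable.
\endproof

We will use the following observation. If $\Sigma$ is a projective K3 surface of Picard number less than $20=h^{1,1}(\Sigma)$, there is a non-zero class $\tau_\Sigma\in H^{1,1}(\Sigma,\R)$ orthogonal to $N_1(\Sigma)$. The intersection form is non-degenerate on $N_1(\Sigma)$, so $\tau_\Sigma\notin N_1(\Sigma)$. The quartic surfaces and the intersections of a quadric and a cubic in Theorem \ref{t:main_3} are such surfaces. A very general surface of either type has Picard number $1$.

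\medskip\noindent
{\bf Proof of Theorem \ref{t:main_3} for blow-ups along curves.}
Let $Y$ be a projective manifold of dimension at least $3$ and let $H$ be a very ample divisor. Let $Y'$ be a smooth three-dimensional linear section of $Y$. Take a very general surface $S\subset Y'$ in the linear system $|dH|$, with $d$ so large that $h^{2,0}(S)>h^{2,0}(Y')$. Consider the Hodge substructure
$$H_{\rm van}:=\ker\big(H_2(S,\Q)\to H_2(Y',\Q)\big).$$
Its $(2,0)$-part is non-zero. Under this condition, the Noether--Lefschetz theorem says that $H_{\rm van}$ contains no non-zero Hodge class. Moreover, $H_{\rm van}$ is spanned by vanishing cycles, which have self-intersection $-2$. See \cite[Ch.~2 and \S3.3]{Voisin} for these two facts.

The intersection form is positive on real classes of type $(2,0)+(0,2)$. Hence $H_{\rm van}\otimes\R$ contains a non-zero class $\tau$ of type $(1,1)$. The subspaces $H_{\rm van}\otimes\R$ and $N_1(S)$ are defined over $\Q$ and have no non-zero rational vector in common. So $\tau\notin N_1(S)$.

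Let $B\subset S$ be a smooth curve in $|lH|$, and let $X$ be the blow-up of $Y$ along $B$. The strict transform of $S$ is isomorphic to $S$, and we identify the two. The exceptional divisor cuts out $B$ on $S$. By \cite[App.~B.6.10]{Fulton}, we have
$$N^*_{S/X}=N^*_{S/Y}\otimes\mO_S(lH).$$
This bundle is ample for $l$ large.

The space $H^2(X,\R)$ is spanned by the classes coming from $Y$ and by the exceptional divisor. The former pair to zero with $\tau$, since $\tau\in H_{\rm van}\otimes\R$. The latter does too, since $\tau\cdot B=l\,\tau\cdot H=0$. So the image of $\tau$ in $H_2(X,\R)$ vanishes. Theorem \ref{t:main_4} applies with $V=S$ and any smooth ample curve $C$ on $S$.

For the explicit example, take $Y=\P^3$, the given quartic $S$, the class $\tau=\tau_S$, and $l=5$. Then $N^*_{S/X}=\mO_S(1)$ and $\tau\cdot H=0$, so the same argument applies.
\hfill$\square$

\begin{remark}\rm\label{r:exact}
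In these examples, $N^*_{S/X}$ is ample on all of $S$. By Proposition \ref{p:negative}, every current $T\in\mC(S)$ is then trapped by $S$. Lemma \ref{l:trapped} and Demailly's theorem for divisors give an exact description: $T$ is approximable in $X$ if and only if its class on $S$ belongs to $N_1(S)$. Thus, on the rational threefold above, any K\"ahler form of the quartic with class outside $N_1(S)$ is already a counterexample to the conjecture. In the next two cases, the conormal bundle is only shown to be ample on a curve, and we rely on Theorem \ref{t:main_2} to obtain a trapped current.
\end{remark}

For hypersurfaces, we need the following lemma.

\begin{lemma}\label{l:kernel}
Let $r\geq2$ and $d\geq2r+4$. There is a surjective morphism
$$\mO(4)\oplus\mO(1)^{\oplus r}\to\mO(d)$$
on $\P^1$ whose kernel is a direct sum of line bundles of negative degree.
\end{lemma}
\proof
Let $s,t$ be homogeneous coordinates. Put $a_j:=2j+3$ for $1\leq j<r$, and $a_r:=d-1$. Then $b_j:=a_{j+1}-a_j\geq2$ for $1\leq j<r$. Consider the morphism with components
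$$g_0:=t^{d-4},\qquad g_j:=s^{a_j}t^{d-1-a_j}\quad(1\leq j\leq r).$$
It is surjective because $g_0$ and $g_r$ have no common zero. The relations
$$s^5g_0=t^2g_1,\qquad s^{b_j}g_j=t^{b_j}g_{j+1}\quad(1\leq j<r)$$
define a morphism from $\mO(-1)\oplus\bigoplus_{j<r}\mO(1-b_j)$ to the kernel. It is injective where $t\neq0$. Both bundles have rank $r$ and degree $r+4-d$, so it is an isomorphism.
\endproof

\noindent
{\bf Proof of Theorem \ref{t:main_3} for hypersurfaces.}
Put $r:=k-2\geq2$, so that $d\geq2r+4$. Use coordinates $x_0,\ldots,x_3,y_1,\ldots,y_r$ on $\P^{k+1}$ in which the quartic is $S=\{f(x)=0,\ y=0\}$. Let $C$ be a smooth hyperplane section of $S$. A hypersurface $X$ of degree $d$ containing $S$ has an equation
$$fg_0+y_1g_1+\cdots+y_rg_r=0,$$
with $\deg g_0=d-4$ and $\deg g_j=d-1$ for $j\geq1$.

Since $r+1\geq3$, general forms $g_0,\ldots,g_r$ have no common zero on $S$. Then $X$ is smooth along $S$. By Bertini's theorem, a general $X$ is also smooth outside $S$. We have
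$$N_{S/X}=\ker\big((g_0,\ldots,g_r):\mO_S(4)\oplus\mO_S(1)^{\oplus r}\to\mO_S(d)\big).$$

Consider the tuples $(g_j)$ with no common zero on $C$. Those for which the kernel over $C$ has ample dual form a Zariski open set \cite[Th.~1.2.17]{Lazarsfeld}. This set is not empty. Indeed, two linear forms without common zero on $C$ define a finite map $C\to\P^1$, and we can pull back the morphism of Lemma \ref{l:kernel}. So $N^*_{S/X}$ is ample on $C$ for general $X$.

By the Lefschetz hyperplane theorem, $H^2(X,\R)$ is spanned by the hyperplane class, which pairs to zero with $\tau_S$. So the image of $\tau_S$ in $H_2(X,\R)$ vanishes. Theorem \ref{t:main_4} applies with $V=S$ and $\tau=\tau_S$.
\hfill$\square$

\medskip\noindent
{\bf End of the proof of Theorem \ref{t:main_3}.}
It remains to treat case (3). Let $\Sigma\subset\P^4$ be the given K3 surface, which has degree $6$. Let $X$ be the blow-up along $\Sigma$, let $V$ be the exceptional divisor, and let $p:V\to\Sigma$ be the associated $\P^1$-bundle. Denote by $H$ the pull-back of the hyperplane class.

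The classes $H$ and $3H-V$ are base point free and form a basis of $H^2(X,\R)$. Hence
$$-K_X=5H-V=2H+(3H-V)$$
lies in the interior of the nef cone. So $X$ is Fano.

Let $D_0$ be a very ample divisor on $V$. Then $D:=D_0+lH|_V$ is very ample for $l\geq0$. Choose a smooth surface $S\in|D|$ and a smooth curve $C\subset S$ in the class $D|_S$. The bundle $N_V$ has degree $-1$ on the fibres of $p$, and $(H|_V)^2$ is the class of six fibres. Therefore
$$\deg N_V|_C=c_1(N_V)\cdot D^2=-6l^2+O(l).$$
Fix $l$ so large that this number is negative. This gives (i).

Put $\tau:=(p|_S)^*\tau_\Sigma$. The map $p|_S$ has positive degree, since $D$ is ample. So $p_*$ sends the image of $\tau$ in $H_2(V,\R)$ to a non-zero multiple of $\tau_\Sigma$. As $p_*N_1(V)\subset N_1(\Sigma)$, this image is not in $N_1(V)$. Finally, for every divisor class $D'$ on $X$, we have
$$\tau\cdot D'|_S=\tau_\Sigma\cdot(p|_S)_*(D'|_S)=0.$$
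Divisor classes span $H^2(X,\R)$, so the image of $\tau$ in $H_2(X,\R)$ vanishes. This gives (ii), and Theorem \ref{t:main_4} completes the proof.
\hfill$\square$

\begin{remark}\rm\label{r:final}
Let $T$ be one of the currents obtained from Theorem \ref{t:main_4}.

(a) Take $\omega$ with rational class. The approximable currents form a closed set. So for small rational $\epsilon>0$, the current $T+\epsilon\omega^{k-1}$ is not approximable. It is strictly positive, has full support and has a rational class.

(b) The current $T$ has continuous potentials on $S$, so its Lelong numbers vanish. In case (2), it is also cohomologous to a positive multiple of $\omega^{k-1}$. Nevertheless, it is not a limit of smooth positive closed forms, nor of positive closed currents with bounded super-potentials. Indeed, such currents have no mass on $V$ by \cite[Lemma 4.2]{DNV}, whereas $T\notin\mK_V$.
\end{remark}

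\end{document}
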